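\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{metatheorem}[theorem]{Meta-theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CI}{\mathcal I}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CX}{\mathcal X}
\newcommand{\oD}{\overline{\mathcal D}}
\newcommand{\Per}{\operatorname{Per}}
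\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\rd}{\mathrm d}
\newcommand{\one}{\mathbf 1}

\title[Large deviations in long-range Ising ferromagnets]{Large deviations and the Wulff construction for long-range Ising ferromagnets up to the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study phase coexistence in ferromagnetic Ising models on $\Z^d$ with interactions of unbounded range. At every temperature below the critical one, we prove a large deviation principle for the magnetization profile and identify its rate function. For couplings $J(z)\sim|z|^{-d-s}$ with $s<1$ and $d\ge1$, the speed in a box of side $N$ is $N^{d-s}$, and the rate function is $2\beta m_*^2$ times the fractional perimeter, where $m_*$ is the spontaneous magnetization. For $s=1$ and $d\ge2$, the speed is $N^{d-1}\log N$ and the rate function is an explicit multiple of the Euclidean perimeter. In both cases the optimal droplet is a Euclidean ball at all temperatures. For $s>1$, and more generally for every irreducible interaction with a finite first moment in $d\ge2$, we prove the Wulff construction.

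It follows that for $s<1$ nonlocal minimal surfaces arise as limits of Ising interfaces at positive temperature. We also obtain exact lower-tail asymptotics for the giant of the long-range random-cluster model with $q=2$. The proofs use correlation inequalities in place of coarse graining.
\end{abstract}

\maketitle

{\footnotesize
\hspace{1em}Keywords: Long-range Ising model, large deviation principle, Wulff construction, fractional perimeter, giant component.

\hspace{1em}MSC Class: 60F10, 60K35, 82B20.
}

\section{Introduction}
In the nearest neighbor Ising model on $\Z^d$, $d\ge2$, below the critical temperature, the average spin $M_N$ in a box of side $N$ converges under the plus state $\mu^+$ to the spontaneous magnetization $m_*>0$. Values above $m_*$ are exponentially unlikely in the volume. A value $m\in(-m_*,m_*)$ is much cheaper, because a droplet of the minus phase produces it:
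\begin{equation}\label{eq:classical}
\lim_{N\to\infty}\frac1{N^{d-1}}\log\mu^+(M_N\le m)=-\min_E\int_{\partial E}\tau(n)\,\rd\mathcal H^{d-1}.
\end{equation}
Here $\tau$ is the \emph{surface tension}, and $E$ ranges over the droplets that cover a fraction at least $(m_*-m)/(2m_*)$ of the box. This is the \emph{Wulff construction}. It was proved, for various boundary conditions, in \cite{DKS,Ioffe} for $d=2$ and in \cite{B99,CP} for $d\ge3$. The proofs for $d\ge3$ rest on Pisztora's coarse graining \cite{Pis}, and they reach the critical temperature by two theorems of Bodineau \cite{B05,B06}. The counterparts for percolation are in \cite{ACC,Cerf}.

Long-range edges change the speed. Jorritsma, Komj\'athy and Mitsche \cite{JKM} studied the lower tail of the giant in a large class of spatial random graphs. For supercritical long-range percolation with edge probabilities of order $|z|^{-d-s}$, $s<d$, they showed that the speed is $\max(N^{d-s},N^{d-1})$, up to a factor $\log N$ that was left undetermined at $s=1$. Their bounds do not give a rate function for this tail. They proposed the random-cluster model as the next case, with the aim of a long-range version of Pisztora's theory. This leads to the following question.
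\begin{equation}\tag{{\bf Q}}\label{question}
\parbox{0.75\linewidth}{\centering\emph{What does phase coexistence cost in a long-range ferromagnet,\\ and which shapes do the phases take?}}
\end{equation}
We answer \eqref{question} for the Ising model, with exact constants and in the whole ordered phase.

\smallskip\noindent
\emph{Long-range ferromagnets.} In these models the spins at $x$ and $y$ interact with strength $J(x-y)\ge0$, and $J(z)\sim|z|^{-d-s}$ for some $s>0$. There is an ordered phase when $d\ge2$, and also when $d=1$ and $s<1$ \cite{Dyson}. To our knowledge, the formation of a droplet has been proved only for $d=1$, at low temperature and for part of the range of $s$ \cite{CMP}. We know of no analogue of \eqref{eq:classical} for $d\ge2$, for any $s$ or any positive temperature.

\begin{metatheorem}[Three regimes of phase coexistence]\label{meta:ldp}
Let $d\ge2$, or $d=1$ and $s<1$, and let the inverse temperature $\beta$ exceed its critical value. The probability that the minus phase occupies the region $NE$ is $\exp(-(1+o(1))\,\mathrm{cost})$, where
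\[
\mathrm{cost}=\begin{cases}
N^{d-s}\cdot2\beta m_*^2\int_E\int_{E^c}|x-y|^{-d-s}\,\rd y\,\rd x,&s<1,\\[2pt]
N^{d-1}\log N\cdot2\beta m_*^2\,\omega_{d-1}\Per(E),&s=1,\\[2pt]
N^{d-1}\cdot\int_{\partial E}\tau(n)\,\rd\mathcal H^{d-1},&s>1,
\end{cases}
\]
and $\omega_{d-1}$ is the volume of the unit ball of $\R^{d-1}$. The optimal droplet is a Euclidean ball for $s\le1$, and the Wulff crystal of $\tau$ for $s>1$.
\end{metatheorem}
Theorem~\ref{thm:ldp} and Corollary~\ref{cor:droplet} make this precise. For $s\le1$ the temperature and the lattice enter the rate function only through the number $\beta m_*^2$. The reason is that the cost then comes from pairs of distant spins on opposite sides of the interface. Such spins are nearly independent, and their means are $m_*$ and $-m_*$. The third line needs no power law: it holds as soon as $\sum_z|z|J(z)<\infty$.

\smallskip\noindent
\emph{Lower tail of the giant.} The random-cluster model with $q=2$ is a dependent long-range percolation model whose infinite cluster has density $\theta=m_*$.
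\begin{metatheorem}[Rate function for the giant]\label{meta:giant}
In the supercritical long-range random-cluster model with $q=2$, the lower tail of the giant has the speed given in Meta-theorem~\ref{meta:ldp}. The rate function for the density of the infinite cluster in a box is the value of an isoperimetric problem.
\end{metatheorem}
The formal statement is Theorem~\ref{thm:giant}. In the notation of \cite{JKM}, where $n=N^d$ and $\alpha=1+s/d$, the speed is $n^{\zeta_\star}$ with $\zeta_\star=\max(2-\alpha,(d-1)/d)$, multiplied by $\log n$ when the two exponents agree.

\section{Formal setting and main results}\label{sec:results}
\subsection{Long-range Ising ferromagnets}
A \emph{kernel} is a summable even function $J:\Z^d\to[0,\infty)$ with $J(0)=0$. An \emph{edge} is a pair $e=\{x,y\}$ of distinct sites, and we write $J_e=J(x-y)$ and $\sigma_e=\sigma_x\sigma_y$. Let $Q=[0,1)^d$ and $\Lambda_N=NQ\cap\Z^d$.

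\begin{definition}[Ising measures]
Let $V\subset\Z^d$ be finite. The Ising measure on $\{\pm1\}^V$ with boundary condition $\xi$ is proportional to $\exp(\beta\sum_{e\cap V\ne\emptyset}J_e\sigma_e)$, where $\sigma=\xi$ outside $V$. Its normalizing constant is $Z_V^\xi$. For the free boundary condition the sum runs over $e\subset V$ only. We write $\mu^0_N$ for the free measure on $\Lambda_N$, and $\mu^+$ for the limit as $V\uparrow\Z^d$ of the measures with $\xi\equiv+1$. Finally, $m_*=m_*(\beta):=\mu^+(\sigma_0)$ and $\beta_c:=\inf\{\beta:m_*(\beta)>0\}$.
\end{definition}

\begin{assumption}\label{ass}
We assume that $\beta>\beta_c$ and that one of the following holds. Each case comes with a speed $a_N$.
\begin{itemize}
\item[(L)] $d\ge1$ and $|z|^{d+s}J(z)\to1$ as $|z|\to\infty$, for some $s\in(0,1)$. Here $a_N:=N^{d-s}$.
\item[(M)] $d\ge2$ and $|z|^{d+1}J(z)\to1$ as $|z|\to\infty$. Here $a_N:=N^{d-1}\log N$.
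\item[(S)] $d\ge2$, $\sum_z|z|J(z)<\infty$, and the support of $J$ generates $\Z^d$. Here $a_N:=N^{d-1}$.
\end{itemize}
\end{assumption}
The letters stand for long, marginal and short. Assumption~\ref{ass} is in force throughout the paper.

\subsection{Interface energies}
In regime (S), let $n$ be a unit vector, and let $V_L$ be the set of sites in a cube of side $L$ that is centered at the origin and has a face orthogonal to $n$. Let $Z^n_{V_L}$ be the normalizing constant for the boundary condition that is $-1$ on $\{x\cdot n<0\}$ and $+1$ elsewhere. The surface tension is
\begin{equation}\label{eq:tau}
\tau(n):=\lim_{L\to\infty}L^{-(d-1)}\log\big(Z^+_{V_L}/Z^n_{V_L}\big).
\end{equation}
We prove in Section~\ref{sec:short} that the limit exists and that its homogeneous extension is a norm on $\R^d$.

Let $U$ be a cube or $\R^d$, with interior $U^\circ$. For a measurable set $E$, let $\Per(E;U)$ be its perimeter in $U^\circ$. When this is finite, $\partial^*E$ is the reduced boundary and $n_E$ is the outer normal \cite{AFP}. Define
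\begin{equation}\label{eq:P}
\CP(E;U):=\begin{cases}
2\beta m_*^2\int_{E\cap U}\int_{U\setminus E}|x-y|^{-d-s}\,\rd y\,\rd x&\text{in (L)},\\[2pt]
2\beta m_*^2\,\omega_{d-1}\Per(E;U)&\text{in (M)},\\[2pt]
\int_{\partial^*E\cap U^\circ}\tau(n_E)\,\rd\mathcal H^{d-1}&\text{in (S)},
\end{cases}
\end{equation}
where the last line is read as $\infty$ if $\Per(E;U)=\infty$.

\subsection{Large deviations of the profile}
We treat two settings together. In the \emph{plus setting}, $\mu=\mu^+$ and $\Omega=\R^d$. In the \emph{free setting}, $\mu=\mu_N^0$ and $\Omega=Q$. The \emph{profile} is the function $X_N(x):=\sigma_{\lfloor Nx\rfloor}$ on $\Omega$. It lies in the space $\CX$ of measurable functions $\Omega\to[-1,1]$, which is compact and metrizable in the weak-$*$ topology of $L^\infty(\Omega)$. Put $\chi_E:=1-2\cdot\one_E$ and
\[
I(f):=\begin{cases}\CP(E;\Omega)&\text{if $f=m_*\chi_E$ for some $E\subset\Omega$ with $|E|<\infty$},\\ \infty&\text{otherwise.}\end{cases}
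\]

\begin{theorem}[Large deviation principle]\label{thm:ldp}
Under Assumption~\ref{ass}, in both settings, $I$ is lower semicontinuous, and for every Borel set $\mathcal A\subset\CX$,
\[
-\inf_{\mathcal A^\circ}I\le\liminf_{N\to\infty}\frac{\log\mu(X_N\in\mathcal A)}{a_N}\le\limsup_{N\to\infty}\frac{\log\mu(X_N\in\mathcal A)}{a_N}\le-\inf_{\overline{\mathcal A}}I.
\]
\end{theorem}

We apply this to the average spin $M_N:=\int_QX_N$. Define
\begin{align*}
\CI^+(v)&:=\min\{\CP(E;\R^d):|E|<\infty,\ |E\cap Q|\ge v\},&&v\in(0,1),\\
\CI^0(v)&:=\min\{\CP(E;Q):E\subset Q,\ v\le|E|\le1-v\},&&v\in(0,\tfrac12).
\end{align*}
In (L) and (M), let $W_v$ be the Euclidean ball of volume $v$. In (S), let it be the dilate of volume $v$ of the Wulff crystal $\{x:x\cdot n\le\tau(n)\text{ for all }n\}$.

\begin{corollary}[Wulff construction]\label{cor:droplet}
The functions $\CI^+$ and $\CI^0$ are positive and continuous, and
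\[
\frac{\log\mu^+\big(M_N\le(1-2v)m_*\big)}{a_N}\longrightarrow-\CI^+(v),\qquad
\frac{\log\mu^0_N\big(|M_N|\le(1-2v)m_*\big)}{a_N}\longrightarrow-\CI^0(v).
\]
Suppose that a translate of $W_v$ fits in $\overline Q$. Then $\CI^+(v)=\CP(W_v;\R^d)$. Moreover, under $\mu^+$ conditioned on $\{M_N\le(1-2v)m_*\}$, the distance from $X_N$ to $\{m_*\chi_{x+W_v}:x+W_v\subset\overline Q\}$ tends to $0$ in probability.
\end{corollary}
For Dyson's model, that is for $d=1$ and $s\in(0,1)$, this gives for all $\beta>\beta_c$ and $|m|<m_*$,
\[
\lim_{N\to\infty}\frac{\log\mu^+(M_N\le m)}{N^{1-s}}=-\frac{4\beta m_*^2}{s(1-s)}\Big(\frac{m_*-m}{2m_*}\Big)^{1-s}.
\]

In regime (L) we can also allow general boundary conditions. Following Caffarelli, Roquejoffre and Savin \cite{CRS}, call $G\subset\R^d$ \emph{$s$-minimal in $Q$} if it minimizes $\iint_{(G\times G^c)\setminus(Q^c\times Q^c)}|x-y|^{-d-s}$ among the sets that agree with $G$ outside $Q$.

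\begin{corollary}[Nonlocal minimal surfaces]\label{cor:minimal}
Assume (L). Consider the Ising measures on $\Lambda_N$ with boundary conditions whose profiles converge weak-$*$ to a function $g$ on $Q^c$. Then $X_N$ satisfies a large deviation principle on $Q$ with speed $a_N$ and rate function $I^g-\min I^g$, where, with $I$ from the free setting,
\[
I^g(f):=I(f)-\beta\int_Q\int_{Q^c}\frac{f(x)g(y)}{|x-y|^{d+s}}\,\rd y\,\rd x .
\]
If $g=m_*\chi_{E_0}$ with $E_0\subset Q^c$, then $X_N$ concentrates on the profiles $m_*\chi_E$ for which $E\cup E_0$ is $s$-minimal in $Q$.
\end{corollary}

\noindent\emph{Related work on phase coexistence.}
Cassandro, Merola and Picco \cite{CMP} treat $d=1$ and $s\in(2-\log_23,1)$, with $\beta$ and $J(1)$ large. In that range they describe the droplet more finely than we do. See \cite{BC} for recent progress on the low-temperature expansions behind such results. For interactions of finite range, the Wulff construction is developed in \cite{BIV} at the temperatures where coarse graining is available. Regime (S) contains the nearest neighbor model, for which we obtain a new proof that does not use the slab percolation theorem \cite{B05,Sev}. At zero temperature, long-range Ising models are linked to nonlocal minimal surfaces in \cite{CDV}; see also \cite{DSV}. Three analogous regimes appear in the $\Gamma$-limits of deterministic nonlocal energies \cite{SV}.

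\subsection{Lower tail of the giant}
Let $\phi^0_N$ be the random-cluster measure on the edges of $\Lambda_N$, with $q=2$ and edge parameters $1-e^{-2\beta J_e}$, and let $\CC_N^{(1)}$ be its largest cluster. Let $\phi^1$ be the wired measure on $\Z^d$, and $\CC_\infty$ the set of sites in infinite clusters. Give the spin $+1$ to $\CC_\infty$ and independent fair signs to the finite clusters. This turns $\phi^0_N$ into $\mu^0_N$ and $\phi^1$ into $\mu^+$, so $\theta:=\phi^1(0\in\CC_\infty)=m_*$ \cite{ACCN,Gri}.

\begin{theorem}[Rate function for the lower tail]\label{thm:giant}
Under Assumption~\ref{ass}, for every $\rho\in(0,\theta)$,
\[
\lim_{N\to\infty}\frac1{a_N}\log\phi^1\big(|\CC_\infty\cap\Lambda_N|\le\rho N^d\big)=-\CI^+(1-\rho/\theta),
\]
and $\log\phi^0_N(|\CC^{(1)}_N|\le\rho N^d)=-\Theta(a_N)$. For $\rho\in[2\theta/3,\theta)$,
\[
\lim_{N\to\infty}\frac1{a_N}\log\phi^0_N\big(|\CC^{(1)}_N|\le\rho N^d\big)=-\CI^0(1-\rho/\theta).
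\]
\end{theorem}
For $q=2$, this is the extension of the lower-tail theorem that was proposed in \cite{JKM}. It needs no condition $s<d$, it shows that the logarithm at $s=1$ is present, and it identifies the constant. For Bernoulli long-range percolation on graphs of polynomial growth, see \cite{MK}.

\begin{remark}[Cases not covered]
Our method is specific to $q=2$. Among the power laws with an ordered phase, only $d=s=1$ is outside Assumption~\ref{ass}. We do not identify the constant for $\CC_N^{(1)}$ when $\rho<2\theta/3$, which requires an analysis of partitions into three or more parts.
\end{remark}

\textbf{Notation.} We put $\eta_N:=a_N/N^d$. Let $\kappa:=s$ in (L), and $\kappa:=1$ in (M) and (S), so that $\kappa<d$. The set of edges with exactly one end in $A$ is $\partial A$, and $\partial_VA$ consists of those that have both ends in $V$. For a set $S$ of edges, $J(S):=\sum_{e\in S}J_e$. In all three regimes,
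\begin{equation}\label{eq:boxboundary}
J(\partial\Lambda_N)\le N^d\sum_zJ(z)\min(1,d|z|/N)\le Ca_N.
\end{equation}
We write $J^{\le R}(z):=J(z)\one_{\{|z|\le R\}}$ and $J^{>R}:=J-J^{\le R}$. The average spin in a finite set $B$ is $M(B)$. For $U\subset\R^d$ and $A\subset\Z^d$, let $U_N:=NU\cap\Z^d$ and $[A]_N:=\{x:\lfloor Nx\rfloor\in A\}$. A \emph{polyhedral} set is a finite union of bounded convex polytopes with non-empty interior. Unless stated otherwise, $c,C>0$ depend only on $d,J,\beta$.

\section{Roadmap of the proofs}
Contour expansions need a low temperature, and Pisztora's coarse graining was developed for bounded range. We use neither. Instead we compare pairs of systems whose couplings differ in sign, by means of an inequality of Lebowitz \cite{Leb}.

\medskip\noindent
\emph{Step 1. Differences of correlations behave like a metric (Section~\ref{sec:prelim}).}
Lebowitz used his inequality to show that two ordered states with equal nearest neighbor correlations have equal even correlations. We make this argument quantitative: the difference of the two-point functions is comparable to a pseudometric. So differences at distance $\ell$ are controlled by the difference in energy, at the price of a factor $1/\eta_\ell$.

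\medskip\noindent
\emph{Step 2. Mixed profiles are negligible (Section~\ref{sec:mixed}).}
We add a weak mean-field interaction inside blocks, once with each sign. Step~1 gives a partial differential inequality for the logarithm of the ratio of the two partition functions. As in \cite{ABF}, we integrate it along characteristics. The outcome is that profiles with $|f|\ne m_*$ cost more than any multiple of $a_N$. This step replaces coarse graining.

\medskip\noindent
\emph{Step 3. The cost of an interface (Section~\ref{sec:cost}).}
We impose the profile $m_*\chi_E$ by a field $H\eta_N\chi_E$ with $H$ large. Its cost is the free energy of a disorder operator in the sense of \cite{KC}. When long edges dominate, we bound this cost from below by switching the long edges on gradually, following the idea of Lebowitz and Pfister \cite{LP}. It matches an upper bound of the type found in \cite{BLP}. When short edges dominate, the cost is subadditive under plus boundary conditions and superadditive under free ones. We show that in the presence of the field the two boundary conditions give nearly the same value. Comparisons of boundary conditions at surface order are also central in \cite{B99,CP,Sev}.

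\medskip\noindent
\emph{Step 4. The large deviation principle (Section~\ref{sec:ldp}).}
The profiles $m_*\chi_E$ are exposed points of the convex set $\{|f|\le m_*\}$. Linear tilts therefore determine their probabilities, although $I$ is not convex.

\section{Preliminaries}\label{sec:prelim}
\subsection{Known facts}
A \emph{ferromagnet} consists of a finite set $V$ of spins, possibly further spins frozen to $+1$, and edges with weights $K_e\ge0$. The edges that meet $V$ have finite total weight, and the law $\av\cdot$ is proportional to $\exp(\sum_{e\cap V\neq\emptyset}K_e\sigma_e)$. We represent a field $h\ge0$ at $x$ by a \emph{field edge} of weight $h$ from $x$ to an auxiliary frozen spin. Field edges are not part of $\partial A$. For a kernel $K$ and $h\ge0$, let $\av\cdot^+_{K,h}$ be the plus state on $\Z^d$ with couplings $K$ and field $h$, let $m(K,h):=\av{\sigma_0}^+_{K,h}$, and let $p(K,h)$ be the pressure. Put $\sigma_A:=\prod_{x\in A}\sigma_x$. The first four facts below are classical, see \cite{Ellis,FV}.
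\begin{enumerate}
\item[(F1)] (Griffiths) In a ferromagnet, $\av{\sigma_A}$ is non-negative and non-decreasing in every weight, and $\av{\sigma_x\sigma_y}\ge\av{\sigma_x}\av{\sigma_y}$.
\item[(F2)] (FKG) With non-negative pair couplings and fields of any sign, the law is stochastically increasing in the fields.
\item[(F3)] The state $\av\cdot^+_{K,h}$ is translation invariant and weakly right-continuous in $h$. The pressure is convex, and $|p(K,h)-p(K',h')|\le\|K-K'\|_1+|h-h'|$. Subgradients in the directions of $h$ and of $J$ are $m(K,h)$ and $\frac12\sum_zJ(z)\av{\sigma_0\sigma_z}^+_{K,h}$.
\item[(F4)] (GHS) The magnetization is concave in $h\ge0$. Hence $\sum_z\big(\av{\sigma_0\sigma_z}^+_{K,h}-m(K,h)^2\big)\le1/h$.
\item[(F5)] (Raoufi \cite{Rao}) For every kernel whose support generates $\Z^d$, the function $m_*(\cdot)$ is continuous on $(\beta_c,\infty)$.
\end{enumerate}

\begin{claim}[A priori bounds]\label{cl:apriori}
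For $\eps>0$ there are $h_1>0$ and $R<\infty$ such that the following holds in both settings. If fields with values in $[0,h_1]$ are added to $\mu$, then $\av{\sigma_x}\le m_*+\eps$, and $\av{\sigma_x\sigma_y}\le m_*^2+\eps$ for $|x-y|>R$. Moreover, for every finite set $B$ of spins and $h\in[0,h_1]$,
\begin{equation}\label{eq:volume}
\mu\big(e^{\pm h|B|M(B)}\big)\le e^{(m_*+\eps)h|B|},\qquad \mu\big(|M(B)|\ge m_*+2\eps\big)\le2e^{-\eps h_1|B|}.
\end{equation}
\end{claim}
\begin{proof}
By (F1), all correlations are at most those of $\av\cdot^+_{\beta J,h_1}$. Choose $h_1$ by (F3) and then $R$ by (F4). Integrating the bound on $\av{\sigma_x}$ over the field gives the first bound in \eqref{eq:volume} for the plus sign. The minus sign gives a smaller value, by (F1) and the exponential series. The second bound follows from Markov's inequality.
\end{proof}

\subsection{Comparing two systems}
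Let $\av\cdot$ be a ferromagnet. Let $\av\cdot'$ be the system with the same spins and edges, and with real weights $K'_e$ such that $|K'_e|\le K_e$. We include the short proof of the next inequality.

\begin{lemma}[Lebowitz's inequality \cite{Leb}]\label{lem:leb}
For all finite sets $A,B$ of spins, $|\av{\sigma_A}'|\le\av{\sigma_A}$ and
\[
\av{\sigma_A}-\av{\sigma_A}'\ge\big|\av{\sigma_A\sigma_B}\av{\sigma_B}'-\av{\sigma_B}\av{\sigma_A\sigma_B}'\big|.
\]
\end{lemma}
\begin{proof}
Sample $\sigma$ and $\sigma'$ independently from the two systems, and put $t_x=\sigma_x\sigma'_x$. Given $t$, the configuration $\sigma$ is a ferromagnet with weights $K_e+K'_et_e\ge0$. So $\sigma_AG(t)$ has non-negative mean for every $G\ge0$. Take $G=1\pm t_A$ for the first claim, and $G=(1-t_A)(1\pm t_B)$ for the second.
\end{proof}

\begin{lemma}[A pseudometric]\label{lem:metric}
Assume that $\av{\sigma_x}\ge m>0$ for all $x$, and let $\Delta(x,y):=\av{\sigma_x\sigma_y}-\av{\sigma_x\sigma_y}'$. Then
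\[
\mathsf d(x,y):=\sup_z\bigg|\frac{\av{\sigma_z\sigma_x}'}{\av{\sigma_z\sigma_x}}-\frac{\av{\sigma_z\sigma_y}'}{\av{\sigma_z\sigma_y}}\bigg|
\]
is a pseudometric on the set of all spins, frozen or not, and $\Delta\le\mathsf d\le m^{-4}\Delta$. The same holds for infinite-volume limits of such pairs of systems.
\end{lemma}
\begin{proof}
The denominators lie in $[m^2,1]$ by (F1). The choice $z=x$ gives $\mathsf d\ge\Delta$. Lemma~\ref{lem:leb} with $\sigma_A=\sigma_x\sigma_y$ and $\sigma_B=\sigma_z\sigma_x$ gives the upper bound. Both (F1) and Lemma~\ref{lem:leb} pass to limits.
\end{proof}

The three speeds enter through the next lemma.

\begin{lemma}[Subadditive functions]\label{lem:subadd}
Let $g:\Z^d\to[0,\infty)$ be even and subadditive, with $g(0)=0$. For all integers $\ell\ge2$,
\[
G(\ell):=\max_{|z|_\infty\le\ell}g(z)\le\frac C{\eta_\ell}\sum_zJ(z)g(z).
\]
In particular, $J(\partial A)\ge c\,a_\ell$ for every finite non-empty $A\subset\Z^d$, where $\ell=\lceil(2|A|)^{1/d}\rceil$.
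\end{lemma}
\begin{proof}
Subadditivity gives $G(\ell)\le\lceil\ell/r\rceil G(r)$ for integers $r\ge1$. The support of $J$ generates $\Z^d$, so $G(1)\le C\sum_z J(z)g(z)$. This settles (S), and also bounded $\ell$ in every regime. In (L) and (M), average the inequality $g(z)\le g(y)+g(y+z)$, for $|z|_\infty\le r$, over $2r<|y|_\infty\le3r$. For all large $r$ we obtain
\[
G(r)\le Cr^{-d}\sum_{r<|y|_\infty\le4r}g(y)\le Cr^\kappa\sum_{r<|y|_\infty\le4r}J(y)g(y).
\]
In (L), take $r=\ell$. In (M), it follows that $G(\ell)\le C\ell\sum_{r<|y|_\infty\le4r}J(y)g(y)$ for all large $r\le\ell$. We sum this over the powers $r$ of $4$.

For the last claim take $g(z)=|A\sd(A+z)|$, so that $\sum_z J(z)g(z)=2J(\partial A)$. Since $\sum_z|A\cap(A+z)|=|A|^2$, some $z\in\Lambda_\ell$ satisfies $|A\cap(A+z)|\le|A|/2$. Hence $G(\ell)\ge|A|\ge c\ell^d$.
\end{proof}

\section{Mixed profiles are negligible}\label{sec:mixed}
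Divide $Q$ into $j^d$ congruent cubes $Q_i$, and put $Y_j(f):=\sum_i|\int_{Q_i}f|$. The goal of this section is the following estimate.

\begin{proposition}[No mixed phase]\label{prop:mixed}
For every $\eps>0$ there is $c_\eps>0$ such that, in both settings and for all $j\ge1$,
\[
\limsup_{N\to\infty}\frac1{a_N}\log\mu\big(Y_j(X_N)\le m_*-\eps\big)\le C-c_\eps j^\kappa.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:boxboundary}, every event in $\Lambda_N$ satisfies $\mu^0_N(\cdot)\le e^{Ca_N}\mu^+(\cdot)$. So it suffices to treat $\mu^+$. Let $\ell=\lfloor N/j\rfloor$, and divide $\Lambda_{j\ell}$ into $j^d$ translates $B_i$ of $\Lambda_\ell$. Then $Y_j(X_N)=j^{-d}\sum_i|M(B_i)|+o(1)$, uniformly in $\sigma$. Put $\nu:=(j\ell)^d$ and
\[
T:=\ell^d\sum_iM(B_i)^2=\ell^{-d}\sum_i\sum_{x,y\in B_i}\sigma_x\sigma_y\in[0,\nu].
\]
Let $\delta\in(0,m_*)$, to be chosen in terms of $\eps$. By (F5), there is $\beta'<\beta$ with $m:=m_*(\beta')\ge m_*-\delta$.

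\smallskip\noindent
\emph{A differential inequality.} Take a finite $V\supset\Lambda_N$ with plus boundary condition, at an inverse temperature $b\in[\beta',\beta]$. Let $\av\cdot_{b,\lambda}$ and $Z(b,\lambda)$ be the law and the partition function after multiplying the weights by $e^{\lambda T}$. For $\lambda\ge0$ define
\[
\Psi(b,\lambda):=\log Z(b,\lambda)-\log Z(b,-\lambda).
\]
The system $\av\cdot_{b,\lambda}$ is a ferromagnet with $\av{\sigma_x}_{b,\lambda}\ge m$ for all $x\in\Z^d$. So Lemma~\ref{lem:metric} applies with $\av\cdot'=\av\cdot_{b,-\lambda}$. The function $g(z):=\sum_{x\in\Z^d}\mathsf d(x,x+z)$ is even and subadditive. It is finite because $\Delta$ vanishes on pairs of frozen spins. Since $\partial_b\Psi=\sum_eJ_e\Delta(e)$, we have $\sum_zJ(z)g(z)\le2m^{-4}\partial_b\Psi$. Lemma~\ref{lem:subadd} now gives a constant $A=Cm^{-4}$ such that
\[
\av T_{b,\lambda}-\av T_{b,-\lambda}=\ell^{-d}\sum_i\sum_{x,y\in B_i}\Delta(x,y)\le2^d\max_{|z|_\infty\le\ell}g(z)\le\frac A{\eta_\ell}\,\partial_b\Psi.
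\]
Moreover, $\partial_\lambda\Psi=\av T_{b,\lambda}+\av T_{b,-\lambda}$, and $\av T_{b,\lambda}\ge m^2\nu$ by (F1). Therefore
\[
\partial_\lambda\Psi+\frac A{\eta_\ell}\,\partial_b\Psi\ge2m^2\nu.
\]
We integrate along the segment from $(\beta',0)$, where $\Psi=0$, to $(\beta,\lambda)$ with $\lambda:=(\beta-\beta')\eta_\ell/A$. This gives $\Psi(\beta,\lambda)\ge2m^2\nu\lambda$. Letting $V\uparrow\Z^d$,
\begin{equation}\label{eq:reflect}
\mu^+(e^{-\lambda T})\le e^{-2m^2\nu\lambda}\,\mu^+(e^{\lambda T}).
\end{equation}

\smallskip\noindent
\emph{Conclusion.} Let $\mathcal B$ be the event that $|M(B_i)|\le m_*+\delta$ for all $i$. By \eqref{eq:volume}, its complement has probability exponentially small in $N^d$. Since $\lambda\nu=o(N^d)$, we get $\mu^+(e^{\lambda T})\le2e^{\lambda\nu(m_*+\delta)^2}$ for large $N$. On $\mathcal B\cap\{Y_j(X_N)\le m_*-\eps\}$ we have $T\le\nu(m_*+\delta)(m_*-\eps/2)$. By \eqref{eq:reflect} and Markov's inequality, this event has probability at most
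\[
2\exp\Big(\lambda\nu\big[(m_*+\delta)(m_*-\eps/2)-2(m_*-\delta)^2+(m_*+\delta)^2\big]\Big).
\]
We choose $\delta$ so that the bracket is at most $-m_*\eps/4$. The proof is complete because $\lambda\nu=A^{-1}(\beta-\beta')j^da_\ell$ and $j^da_\ell/a_N\to j^\kappa$.
\end{proof}

\section{The cost of an interface}\label{sec:cost}
In the free setting let $U=Q$. In the plus setting let $U=[-k,k)^d$ for an integer $k\ge1$. For a measurable $E\subset\Omega$ and $H>0$, define
\begin{gather*}
\Phi_N(E,H):=\log\mu\big(e^{Ha_N\int_UX_N}\big)-\log\mu\big(e^{Ha_N\int_U\chi_EX_N}\big),\\
\underline\Phi(E):=\liminf_{H\to\infty}\liminf_{N\to\infty}\Phi_N(E,H)/a_N.
\end{gather*}
By (F1) and the exponential series, $\Phi_N\ge0$. This section proves the following proposition.

\begin{proposition}[Cost of a profile]\label{prop:cost}\
\begin{enumerate}[(i)]
\item For every measurable $E$, we have $\underline\Phi(E)\ge\CP(E;U)$.
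\item In the plus setting, $\underline\Phi(E)\ge c|E\cap U|^{1-\kappa/d}$.
\item If $E\subset U$ is polyhedral, then $\limsup_N\Phi_N(E,H)/a_N\le\CP(E;\Omega)$ for every $H>0$.
\end{enumerate}
\end{proposition}

\subsection{Reversing the signs of edges}
Let $S$ be a set of edges of a ferromagnet. Let $Z(S)$ be the partition function after replacing $K_e$ by $-K_e$ for all $e\in S$, and define
\[
\CD(S):=\log\frac{Z(\emptyset)}{Z(S)}=-\log\Big\langle\exp\Big(-2\sum_{e\in S}K_e\sigma_e\Big)\Big\rangle.
\]
The last expression also defines $\CD(S)$ in a plus state on $\Z^d$ when $K(S)<\infty$, and it is then the limit of the finite-volume values. We write $\mathsf f(A)$ for the set of field edges at the sites of $A$.

\begin{lemma}[Properties of $\CD$]\label{lem:D}\
\begin{enumerate}
\item[(D1)] $0\le\CD(S)\le2\sum_{e\in S}K_e\av{\sigma_e}$, and $|\CD(S)-\CD(S')|\le2K(S\sd S')$.
\item[(D2)] $\CD(S\sd\partial A\sd\mathsf f(A))=\CD(S)$ for every finite set $A$ of non-frozen spins.
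\item[(D3)] $\CD(S)$ is non-decreasing in every weight.
\item[(D4)] $\CD(S\sd S')\le\CD(S)+\CD(S')$.
\end{enumerate}
\end{lemma}
\begin{proof}
By continuity we may assume that there are finitely many edges. The upper bounds in (D1) follow from Jensen's inequality and from the definition. For (D2), flip the spins in $A$.

Identify all frozen spins, and let $\phi$ be the random-cluster measure with $q=2$ and $p_e=1-e^{-2K_e}$. Expand $e^{\pm K_e\sigma_e}=e^{K_e}(1-p_e+p_e\one_{\{\sigma_e=\pm1\}})$ in $Z(S)$. The constraints imposed by the open edges can be satisfied exactly when every open cycle has an even number of edges in $S$, and the number of solutions is then the same as for $S=\emptyset$. Hence
\[
e^{-\CD(S)}=\phi(\text{every open cycle has an even number of edges in }S).
\]
So $\CD\ge0$. The event is decreasing and $\phi$ is stochastically increasing in every $p_e$ \cite{Gri}, which gives (D3). If the event holds for $S$ and for $S'$, then it holds for $S\sd S'$. So (D4) follows from the FKG inequality for $\phi$.
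\end{proof}

Freezing a spin is the limit of a large field. So by (D3), $\CD$ increases when we impose plus boundary conditions, and it decreases when we delete edges.

Choose sets $E_N\subset U_N$ with $[E_N]_N\to E\cap U$ in $L^1$, and put $h:=H\eta_N$. For every such choice,
\begin{equation}\label{eq:PhiD}
\Phi_N(E,H)=\CD(\mathsf f(E_N))+o(a_N)=\CD(\partial E_N)+o(a_N),
\end{equation}
where $\CD$ refers to $\mu$ with the field $h$ added on $U_N$. In the free setting, the edges that are not contained in $\Lambda_N$ have weight zero.

The next lemma is a version of the argument in \cite{LP}.

\begin{lemma}[A minimal cut bound]\label{lem:mincut}
Consider a ferromagnet on $V$ with couplings $K^0+K^1$ and fields $h^0+h^1$, all four terms being non-negative. Suppose that in the ferromagnet with couplings $K^0$ and fields $h^0$ all magnetizations are positive, and that they are at least $m$ at every site touched by $K^1$ or $h^1$. Then, for $B\subset V$,
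\[
\CD(\mathsf f(B))\ge2\min_{A\subset V}\Big[m^2K^1(\partial A)+m\sum_{x\in A\sd B}h^1_x\Big].
\]
\end{lemma}
\begin{proof}
Use the couplings $K^0+tK^1$ and fields $h^0+th^1$, for $t\in[0,1]$. Let $m_x$ and $m'_x$ be the magnetizations before and after reversing the fields on $B$, and put $u_x:=m'_x/m_x\in[-1,1]$. Lemma~\ref{lem:leb}, applied to $\sigma_x\sigma_y$ and $\sigma_x$, gives $\Delta(x,y)\ge m_xm_y|u_x-u_y|$. Hence
\[
\frac{\rd}{\rd t}\CD(\mathsf f(B))\ge m^2\sum_{e=\{x,y\}}K^1_e|u_x-u_y|+m\sum_xh^1_x\big(1-\chi_B(x)u_x\big).
\]
Let $A_r:=\{x:u_x<r\}$. For $r\in(-1,1)$ this is a subset of $V$, because $u=1$ at frozen spins. The right-hand side equals
\[
\int_{-1}^1\Big[m^2K^1(\partial A_r)+m\sum_{x\in A_r\sd B}h^1_x\Big]\rd r.
\]
Integrate over $t$ and use that $\CD\ge0$ at $t=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cost}(ii)]
Fix $\beta'\in(\beta_c,\beta)$. Apply Lemma~\ref{lem:mincut} in a large box with plus boundary condition, with $K^0=\beta'J$, $K^1=(\beta-\beta')J$, $h^0=0$, $h^1=h\one_{U_N}$ and $m=m_*(\beta')$. Letting the box increase to $\Z^d$,
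\[
\CD(\mathsf f(E_N))\ge c\inf_{A\text{ finite}}\big[J(\partial A)+h|E_N\setminus A|\big].
\]
We may assume that $|E\cap U|>0$. If $|A|\ge|E_N|/2$, then $J(\partial A)\ge(c|E\cap U|^{1-\kappa/d}-o(1))a_N$ by Lemma~\ref{lem:subadd}. Otherwise the second term is at least $(H|E\cap U|/2-o(1))a_N$. Let $H\to\infty$.
\end{proof}

To use Lemma~\ref{lem:mincut} with free boundary conditions, we need to know that a weak field magnetizes a box.

\begin{claim}[A weak field suffices]\label{cl:field}
Let $K\le\beta J$ be a kernel, $\ell\ge2$ and $h>0$. If a ferromagnet has couplings at least $K$ and fields at least $h$ on the sites of $x+[-\ell,\ell]^d$, then $\av{\sigma_x}\ge m(K,0)-C\eta_\ell/h$.
\end{claim}
\begin{proof}
Let $Z^0(h)$ and $Z^+(h)$ be the free and plus partition functions on $\Lambda_\ell$ with couplings $K$ and field $h$. By convexity and \eqref{eq:boxboundary}, the free magnetizations satisfy
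\[
h\sum_{y\in\Lambda_\ell}\av{\sigma_y}^0_h\ge\log\frac{Z^0(h)}{Z^0(0)}\ge\log\frac{Z^+(h)}{Z^+(0)}-Ca_\ell\ge h\ell^dm(K,0)-Ca_\ell.
\]
So the bound holds in the free box at some site $y$. Translate the box so that $y$ moves to $x$, and use (F1).
\end{proof}

\begin{claim}[Switching on a part of the interaction]\label{cl:switch}
Write $\beta J=K^0+K^1$ with two kernels, let $0<m<m(K^0,0)$, and let $U'$ be an open cube with closure in $U^\circ$. If $\underline\Phi(E)<\infty$, then along some sequence $N\to\infty$ there are sets $A_N\subset\Z^d$ with $[A_N]_N\to E$ in $L^1(U')$ and
\[
\underline\Phi(E)\ge2m^2\liminf a_N^{-1}K^1(\partial_{U'_N}A_N).
\]
\end{claim}
\begin{proof}
By (D3), the value $\CD(\mathsf f(E_N))$ in \eqref{eq:PhiD} can only decrease if we pass to the following free system on $U_N$. It has couplings $K^0$ and field $h/2$ everywhere, and in addition couplings $K^1$ and field $h/2$ inside $U'_N$. Apply Claim~\ref{cl:field} with $\ell=\lfloor rN\rfloor$, for a small fixed $r>0$. The error term is at most $Cr^{-\kappa}/H$ for large $N$. So the hypothesis of Lemma~\ref{lem:mincut} holds for all large $H$ and $N$, and some set $A$ satisfies
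\[
\CD(\mathsf f(E_N))\ge2m^2K^1(\partial_{U'_N}A)+mHa_NN^{-d}\big|(A\sd E_N)\cap U'_N\big|.
\]
Take a sequence of such pairs $(H,N)$, both tending to infinity, along which $\CD(\mathsf f(E_N))/a_N\to\underline\Phi(E)$. The last term forces $[A]_N\to E$ in $L^1(U')$.
\end{proof}

\subsection{When long edges dominate}\label{sec:long}
We prove Proposition~\ref{prop:cost}(i) and (iii) in the regimes (L) and (M). The sharp constant in (i) requires that almost all of the long-range interaction can be placed in $K^1$. The next lemma allows this.

\begin{lemma}[Weakening the long edges]\label{lem:stable}
For all $\beta',\eps>0$ there is $R<\infty$ such that
\[
m(\beta'J^{\le R}+\eps J,0)\ge m_*(\beta')-2\eps.
\]
\end{lemma}
\begin{proof}
\emph{Trading field for interaction.} Let $K$ be any kernel, $0<h'<h$, $\delta>0$, $\ell\ge2$ and $m:=m(K,h)$. Put $\Delta_t(z):=\av{\sigma_0\sigma_z}^+_{K+tJ,h}-\av{\sigma_0\sigma_z}^+_{K+tJ,h'}$. By (F3),
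\[
\frac12\int_0^\delta\sum_zJ(z)\Delta_t(z)\,\rd t=\Big[p(K+tJ,h)-p(K+tJ,h')\Big]_{t=0}^{t=\delta}\le h.
\]
So some $t\in[0,\delta]$ satisfies $\sum_zJ(z)\Delta_t(z)\le2h/\delta$. For this $t$, the pseudometric of Lemma~\ref{lem:metric} is translation invariant, so $z\mapsto\mathsf d(0,z)$ is even and subadditive. By Lemma~\ref{lem:subadd}, $\Delta_t(z)\le Ch/(\delta m^4\eta_\ell)$ for $z\in\Lambda_\ell$. We average over $z\in\Lambda_\ell$, and use (F1) at the field $h$ and (F4) at the field $h'$. This gives
\[
m(K+\delta J,h')^2\ge m(K+tJ,h')^2\ge m^2-\frac{Ch}{\delta m^4\eta_\ell}-\frac1{h'\ell^d}.
\]
Since $\kappa<d$, we can fix $\gamma>0$ with $1-\gamma-\kappa(1+2\gamma)/d\ge\gamma$. For $h<1$, choose $\delta=h^\gamma$, $h'=h^{1+\gamma}$ and $\ell=\lceil h^{-(1+2\gamma)/d}\rceil$. As $\eta_\ell\ge c\ell^{-\kappa}$,
\begin{equation}\label{eq:trade}
m(K+h^\gamma J,h^{1+\gamma})^2\ge m(K,h)^2-Ch^\gamma m(K,h)^{-4}.
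\end{equation}

\smallskip\noindent
\emph{Iteration.} Let $h_{i+1}=h_i^{1+\gamma}$, and note that $\sum_ih_i^\gamma\to0$ as $h_0\to0$. Put $m_i:=m(K+\sum_{k<i}h_k^\gamma J,h_i)$. Choose $h_0$ small in terms of $\eps$ and $J$ only, so that in particular $\sum_ih_i^\gamma\le\eps$. If $m_0\ge\eps$, then \eqref{eq:trade} and induction give $m_i^2\ge m_0^2-\eps^2/4$ for all $i$. Thus $m(K+\eps J,h_i)\ge m_0-\eps$, a bound that is trivial if $m_0<\eps$. By right-continuity in the field, every kernel $K$ satisfies
\[
m(K+\eps J,0)\ge m(K,h_0)-\eps.
\]
Finally, take $K=\beta'J^{\le R}$. By (F3),
\[
h_0m(K,h_0)\ge p(K,h_0)-p(K,0)\ge h_0m_*(\beta')-2\beta'\|J^{>R}\|_1,
\]
which is at least $h_0(m_*(\beta')-\eps)$ for large $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cost}(i) in (L) and (M)]
We may assume that $\underline\Phi(E)<\infty$. Let $\eps$ be small, put $\beta'=\beta-\eps$, and take $R$ from Lemma~\ref{lem:stable}. Apply Claim~\ref{cl:switch} with $K^0=\beta'J^{\le R}+\eps J$, $K^1=\beta'J^{>R}$ and $m=m_*(\beta')-3\eps$. The deterministic Lemma~\ref{lem:liminf} then gives
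\[
\underline\Phi(E)\ge\frac{\beta'(m_*(\beta')-3\eps)^2}{\beta m_*^2}\,\CP(E;U').
\]
Let $\eps\to0$, using (F5), and let $U'\uparrow U^\circ$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cost}(iii) in (L) and (M)]
For $w\in(0,1)^d$ take
\begin{equation}\label{eq:EN}
E_N=\{x\in\Z^d:x+w\in NE\}.
\end{equation}
The error in \eqref{eq:PhiD} is uniform in $w$, so we may average over $w$. The average number of sites $x\in E_N$ with $x+z\in\Omega_N\setminus E_N$ is $N^d\psi(z/N)$, where
\[
\psi(y):=|\{x\in E:x+y\in\Omega\setminus E\}|\le\min\Big(|E|,\int_{\partial E\cap\Omega^\circ}(y\cdot n_E)_+\,\rd\mathcal H^{d-1}\Big).
\]
The edges of length at most $R$ therefore have average weight $O(N^{d-1})=o(a_N)$. By (D1) and Claim~\ref{cl:apriori}, for every $\eps>0$,
\[
\Phi_N(E,H)\le2\beta(m_*^2+\eps)N^d\sum_zJ(z)\psi(z/N)+o(a_N).
\]
In (L), the function $\psi$ is continuous and at most a multiple of $\min(1,|y|)$. So the Riemann sums $N^s\sum_zJ(z)\psi(z/N)$ converge to
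\[
\int\psi(y)|y|^{-d-s}\,\rd y=\int_E\int_{\Omega\setminus E}|x-y|^{-d-s}\,\rd y\,\rd x.
\]
In (M), the terms with $|z|>N$ contribute $O(N^{d-1})$. For the other terms we use the second bound on $\psi$, together with $\sum_{|z|\le N}J(z)(z\cdot n)_+=(\omega_{d-1}+o(1))\log N$.
\end{proof}

\subsection{When short edges dominate}\label{sec:short}
Assume (S). We first define the surface tension by an infimum. Lemma~\ref{lem:glue} will show that it agrees with \eqref{eq:tau}.

A \emph{flat piece} is a polyhedral subset $F$ of a hyperplane, and $|F|$ is its area. A \emph{square} is a flat piece that is a $(d-1)$-dimensional cube. Let $S(F)$ be the set of edges $\{x,y\}$ whose segment $[x,y]$ meets $F$. Let $\CD_h$ refer to the state $\av\cdot^+_{\beta J,h}$, and put
\[
\oD_h(F):=\int_{[0,1]^d}\CD_h\big(S(F-w)\big)\,\rd w,\qquad
\tau(n):=\inf\Big\{\frac{\oD_0(F)}{|F|}:F\text{ a square orthogonal to }n\Big\}.
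\]
The integrand is $\Z^d$-periodic, so $\oD_h$ is invariant under all translations of $\R^d$. If $F$ has normal $n$, the average of $J(S(F-w))$ is $\frac12|F|\sum_zJ(z)|z\cdot n|$. Hence $\oD_h(F)\le C|F|$ by (D1).

For almost every $w$, no site lies in the hyperplane of $F-w$, and no segment between sites meets the relative boundary of $F-w$. This has two consequences. First, a decomposition of $F$ into flat pieces partitions $S(F-w)$, so $\oD_h$ is \emph{subadditive} by (D4). Second, if the flat pieces $F_0,\dots,F_k$ form the boundary of a polyhedral set $P$, then
\begin{equation}\label{eq:faces}
\partial\big((P-w)\cap\Z^d\big)=S(F_0-w)\sd\cdots\sd S(F_k-w).
\end{equation}
So $\oD_0(F_0)\le\sum_{i\ge1}\oD_0(F_i)$ by (D2) and (D4). This is a form of the pyramidal inequality of \cite{MMR}.

\begin{claim}[Surface tension of flat pieces]\label{cl:flat}
For every flat piece $F$ with normal $n$,
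\[
\lim_{h\downarrow0}\limsup_{L\to\infty}\frac{\oD_h(LF)}{|LF|}\le\tau(n),\qquad\lim_{L\to\infty}\frac{\oD_0(LF)}{|LF|}=\tau(n).
\]
The homogeneous extension of $\tau$ is even, finite and convex.
\end{claim}
\begin{proof}
Take a square $F'$ orthogonal to $n$ with $\oD_0(F')<(\tau(n)+\eps)|F'|$. By (F3) and dominated convergence, the same holds for $\oD_h$ when $h$ is small. Tile $LF$ by translates of $F'$, up to a remainder of area $o(L^{d-1})$. Subadditivity gives the first claim, and with it the upper bound in the second. For the lower bound, take a square $G\supset F$. Then
\[
\tau(n)|LG|\le\oD_0(LF)+\oD_0(L(G\setminus F))\le\oD_0(LF)+(\tau(n)+o(1))|L(G\setminus F)|.
\]
For convexity, let $y_1,y_2$ be linearly independent and $y_0=-y_1-y_2$. In their plane there is a triangle whose sides have outer normals $y_i/|y_i|$ and lengths $|y_i|$. Let $P$ be its product with a $(d-2)$-dimensional cube of side $r$, or the triangle itself if $d=2$. The pyramidal inequality for $LP$, with $L\to\infty$, gives $\tau(y_0)\le\tau(y_1)+\tau(y_2)+O(1/r)$. Let $r\to\infty$.
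\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cost}(iii) in (S)]
Decompose $\partial E\cap\Omega^\circ$ into flat pieces $F_i$, and take $E_N$ as in \eqref{eq:EN}. In the free setting, no segment between sites of $\Lambda_N$ meets the boundary of $NQ-w$. So in both settings, \eqref{eq:faces} shows that $\partial E_N$ agrees with the symmetric difference of the sets $S(NF_i-w)$ on all edges of positive weight. By \eqref{eq:PhiD}, (D3) and (D4), for every fixed $h_1>0$,
\[
\Phi_N(E,H)\le\sum_i\oD_{h_1}(NF_i)+o(a_N).
\]
Now apply Claim~\ref{cl:flat}.
\end{proof}

Fix $\beta'\in(\beta_c,\beta)$. Claim~\ref{cl:switch} with $K^0=\beta'J$, followed by Lemma~\ref{lem:liminf}, gives the rough bound
\begin{equation}\label{eq:rough}
\underline\Phi(E)\ge c\Per(E;U).
\end{equation}
Comparing \eqref{eq:rough} with Proposition~\ref{prop:cost}(iii) for thin plates with normal $n$, we find that $\tau(n)\ge c$. So $\tau$ is a norm.

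For the sharp bound we must remove the boundary condition. Let $\Gamma$ be a cube of side $L$, with any center and with a face orthogonal to $n$. Let $\Pi$ be the hyperplane through the center that is orthogonal to $n$. Put $V=\Gamma\cap\Z^d$, and let $V^-$ be the set of its sites on the negative side of $\Pi$. We write $\CD^0_{V,h}$ and $\CD^+_{V,h}$ for $\CD$ in the system on $V$ with field $h$ and with free or plus boundary condition.

\begin{lemma}[Removing the boundary condition]\label{lem:glue}
For $H\ge400$, as $L\to\infty$ with the orientation of $\Gamma$ fixed,
\[
\CD^0_{V,H/L}\big(\mathsf f(V^-)\big)\ge\big(\tau(n)-CH^{-1/2}-o(1)\big)L^{d-1}.
\]
Moreover, \eqref{eq:tau} holds.
\end{lemma}
\begin{proof}
Put $h=H/L$ and $\delta=H^{-1/2}$. Let $\Gamma_t$ be the cube of side $L-2t$ concentric with $\Gamma$, and $F:=\Pi\cap\Gamma_{5\delta L}$. For a generic $w\in[0,1]^d$, let $S$ consist of the edges of $S(F-w)$ of length at most $\delta L$. All bounds below hold for large $L$, uniformly in $w$ and in the center. The edges of $S$ lie in the \emph{core} $V\cap\Gamma_{3\delta L}$.

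We will use the following count. The number of edges $\{x,x+z\}$ whose segment meets a set $G$ is at most $C|z|$ times the volume of the unit neighborhood of $G$. By (S), this gives
\begin{equation}\label{eq:counts}
J(S)+J(\partial V)\le CL^{d-1},\qquad J\big(S(F-w)\setminus S\big)=o(L^{d-1}).
\end{equation}
The main step is to prove that
\begin{equation}\label{eq:glue}
\CD^+_{V,h}(S)\le\CD^0_{V,h}(S)+C\delta L^{d-1}.
\end{equation}

\smallskip\noindent
\emph{Three systems.} All three have the field $h$ on $V$. Let $\av\cdot^+$ have plus boundary condition. Let $\av\cdot'$ have free boundary condition and reversed couplings on $S$. Let $\av\cdot^{\mathrm{up}}$ have the spins frozen to $+1$ both outside $V$ and in the core. Conditioning on the spins in the core and using (F2), we see that $\av\cdot^{\mathrm{up}}$ stochastically dominates both $\av\cdot^+$ and $\av\cdot'$.

\smallskip\noindent
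\emph{Cutting along an intermediate surface.} Let $t\in[\delta L,2\delta L]$ and $V_t:=V\cap\Gamma_t$. Given the spins in $V_t$, sum the Boltzmann weight over the spins in $V\setminus V_t$, once with plus and once with free boundary condition. Let $G(\sigma_{V_t})$ be the logarithm of the ratio of the first sum to the second. It does not depend on the signs of the couplings on $S$, because these edges lie in $V_t$. By Jensen's inequality,
\[
\log\frac{Z^+(S)}{Z^0(S)}=\log\av{e^G}'\ge\av G',\qquad\log\frac{Z^0(\emptyset)}{Z^+(\emptyset)}=\log\av{e^{-G}}^+\ge-\av G^+.
\]
Hence $\CD^+_{V,h}(S)-\CD^0_{V,h}(S)\le\av G^+-\av G'$.

Regard the spins in $V_t$ as variables in $[-1,1]$. Then $\partial G/\partial\sigma_x=\beta\sum_{y\notin V_t}J(x-y)\,r_y$. Here $r_y=1$ for $y\notin V$, and for $y\in V\setminus V_t$ it is the difference of the conditional means of $\sigma_y$ under the two boundary conditions. By (F2), $r_y\in[0,2]$. So with $b_x(t):=2\beta\sum_{y\notin V_t}J(x-y)$, both $G$ and $\sum_{x\in V_t}b_x(t)\sigma_x-G$ are increasing functions. The stochastic domination gives
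\begin{equation}\label{eq:cut}
\CD^+_{V,h}(S)-\CD^0_{V,h}(S)\le\av G^{\mathrm{up}}-\av G'\le\sum_{x\in V_t}b_x(t)\big(\av{\sigma_x}^{\mathrm{up}}-\av{\sigma_x}'\big).
\end{equation}
All terms in the last sum are non-negative.

\smallskip\noindent
\emph{Averaging over the surface.} The sites in $\Gamma_{5\delta L/2}$ contribute at most $CL^d\sum_{|z|\ge\delta L/2}J(z)=o(L^{d-1})$ to \eqref{eq:cut}. The other sites lie in $B:=V\cap(\Gamma_{\delta L}\setminus\Gamma_{5\delta L/2})$. They are at distance at least $\delta L/2$ from the core and from $V^c$. Since also $h\to0$, we have $\av{\sigma_x}^{\mathrm{up}}\le m_*+o(1)$ uniformly on $B$.

For given $x$ and $y$, the values of $t$ with $x\in\Gamma_t$ and $y\notin\Gamma_t$ form an interval of length at most $|x-y|$. So the average of $b_x(t)\one_{\{x\in V_t\}}$ over $t\in[\delta L,2\delta L]$ is at most $C/(\delta L)$. Thus
\begin{equation}\label{eq:cut2}
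\CD^+_{V,h}(S)-\CD^0_{V,h}(S)\le\frac C{\delta L}\sum_{x\in B}\big(m_*-\av{\sigma_x}'\big)+o(L^{d-1}).
\end{equation}
Let $\widetilde Z$ denote partition functions with the field on $B$ set to zero. By convexity in this field, \eqref{eq:counts} and (F1),
\[
h\sum_{x\in B}\av{\sigma_x}'\ge\log\frac{Z^0(S)}{\widetilde Z^0(S)}\ge\log\frac{Z^+(\emptyset)}{\widetilde Z^+(\emptyset)}-CL^{d-1}\ge hm_*|B|-CL^{d-1}.
\]
So the sum in \eqref{eq:cut2} is at most $CL^d/H=C\delta^2L^d$. This proves \eqref{eq:glue}.

\smallskip\noindent
\emph{Conclusion.} By (D3) and \eqref{eq:glue},
\[
\CD_0(S)\le\CD^+_{V,0}(S)\le\CD^+_{V,h}(S)\le\CD^0_{V,h}(S)+C\delta L^{d-1}\le\CD_h(S)+C\delta L^{d-1}.
\]
We average over $w$, and apply \eqref{eq:counts} and Claim~\ref{cl:flat} to the two ends. It follows that the averages of $\CD^0_{V,h}(S)$ and of $\CD^+_{V,0}(S)$ are within $(C\delta+o(1))L^{d-1}$ of $\tau(n)L^{d-1}$.

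Let $A$ be the set of sites of $V$ on the negative side of $\Pi-w$. Then $S\subset\partial_VA$. An edge of $\partial_VA\setminus S$ is longer than $\delta L$, or it crosses $\Pi-w$ in a rim of width $O(\delta L)$ around $F-w$. So $J(\partial_VA\setminus S)\le C\delta L^{d-1}$. Also, $h|A\sd V^-|=O(HL^{d-2})$. By (D1) and (D2), $\CD^0_{V,h}(\mathsf f(V^-))$ is within $C\delta L^{d-1}$ of $\CD^0_{V,h}(S)$. This proves the first claim.

For \eqref{eq:tau}, center $\Gamma$ at the origin. Then $\log(Z^+_V/Z^n_V)=\CD^+_{V,0}(S^n)$, where $S^n$ consists of the edges of $\partial V$ whose outer end is on the negative side of $\Pi$. By (D2), we may replace $S^n$ by $S^n\sd\partial A$. This set consists of $\partial_VA$ and of some edges of $\partial V$. Each of the latter is longer than $\delta L$, or it leaves $\Gamma$ within distance $2\delta L$ of $\Pi$. So $\log(Z^+_V/Z^n_V)$ is within $C\delta L^{d-1}$ of $\CD^+_{V,0}(S)$. Let $L\to\infty$ and then $H\to\infty$.
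\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cost}(i) in (S)]
By \eqref{eq:rough}, we may assume that $\Per(E;U)<\infty$. Let $\eps$ be small, and take the cubes $\Gamma^i$, with sides $r_i$ and normals $n_i$, from fact (G2) in Appendix~\ref{app:gmt}. Put $V^i=N\Gamma^i\cap\Z^d$, $H_0=\eps^{-1/2}$ and $h_i=H_0/(r_iN)$. If $H\ge H_0/\min_ir_i$, then $h_i\le h$ for all $i$.

In \eqref{eq:PhiD}, delete all edges that do not lie in a single $V^i$, lower the field on $V^i$ to $h_i$, and lower it to zero elsewhere. The partition functions then factorize. By (D3), (D1) and Lemma~\ref{lem:glue},
\[
\CD(\mathsf f(E_N))\ge\sum_i\CD^0_{V^i,h_i}\big(\mathsf f(E_N\cap V^i)\big)\ge\sum_i\big(\tau(n_i)-CH_0^{-1/2}-2H_0\eps-o(1)\big)(r_iN)^{d-1}.
\]
Since $\tau(n_i)\ge c$, this gives $\underline\Phi(E)\ge(1-C\eps^{1/4})(\CP(E;U)-\eps)$. Let $\eps\to0$.
\end{proof}

\section{The large deviation principle and its consequences}\label{sec:ldp}
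\subsection{The profile}
We first evaluate the first term in the definition of $\Phi_N$.
\begin{claim}[Normalization]\label{cl:norm}
For every $H>0$, we have $a_N^{-1}\log\mu\big(e^{Ha_N\int_UX_N}\big)\to Hm_*|U|$.
\end{claim}
\begin{proof}
The upper bound follows from \eqref{eq:volume}, because $H\eta_N\to0$. In the plus setting, the lower bound is Jensen's inequality. In the free setting, fix $\eps>0$. By Proposition~\ref{prop:mixed}, there is $j$ such that $Y_j(X_N)\ge m_*-\eps$ with probability at least $1/2$ for large $N$. So for some union $E$ of the cubes $Q_i$, we have $\int_Q\chi_EX_N\ge m_*-\eps$ with probability at least $2^{-j^d-1}$. Now use that $\Phi_N(E,H)\ge0$.
\end{proof}
Put $F_E(f):=\int_U(\chi_Ef-m_*)$, which is a continuous function on $\CX$. By Claim~\ref{cl:norm},
\begin{equation}\label{eq:laplace}
\log\mu\big(e^{Ha_NF_E(X_N)}\big)=-\Phi_N(E,H)+o(a_N).
\end{equation}

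\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
Since $\CX$ is compact, it suffices by \cite[Theorem~4.1.11]{DZ} to show that for every $f\in\CX$,
\begin{equation}\label{eq:local}
\inf_{\CN}\limsup_{N\to\infty}\frac{\log\mu(X_N\in\CN)}{a_N}\le-I(f)\le\inf_{\CN}\liminf_{N\to\infty}\frac{\log\mu(X_N\in\CN)}{a_N},
\end{equation}
where $\CN$ ranges over the open neighborhoods of $f$. This also implies that $I$ is lower semicontinuous.

\smallskip\noindent
\emph{Upper bound.} We distinguish three cases. If $|f|>m_*$ on a set of positive measure, then the average of $f$ over some cube exceeds $m_*$ in absolute value. By \eqref{eq:volume}, a neighborhood of $f$ has probability exponentially small in $N^d$.

Next, suppose that $|f|\le m_*$, with strict inequality on a set of positive measure. After an integer translation in the plus setting, $\int_Q|f|<m_*-\eps$ for some $\eps>0$. Then $\{Y_j<m_*-\eps\}$ is a neighborhood of $f$ for every $j$. By Proposition~\ref{prop:mixed}, the left-hand side of \eqref{eq:local} is $-\infty$.

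Finally, let $f=m_*\chi_E$. The set $\{F_E>-\eps\}$ is a neighborhood of $f$. By \eqref{eq:laplace}, its probability is at most $\exp((H\eps+o(1))a_N-\Phi_N(E,H))$. Letting $\eps\to0$ and then $H\to\infty$ shows that the left-hand side of \eqref{eq:local} is at most $-\underline\Phi(E)$. In the free setting we conclude by Proposition~\ref{prop:cost}(i). In the plus setting we let $U\uparrow\R^d$, and use part (i) if $|E|<\infty$ and part (ii) if $|E|=\infty$.

\smallskip\noindent
\emph{Lower bound.} By fact (G1) in Appendix~\ref{app:gmt}, it suffices to treat $f=m_*\chi_E$ with $E$ polyhedral. Given $\CN$, choose $U\supset E$ so large that every profile that equals $f$ on $U$ lies in $\CN$. On the compact set $\mathcal K:=\{g\in\CX:|g|\le m_*\}$ we have $F_E\le0$, with equality only if $g=f$ on $U$. So there is $\gamma>0$ with $F_E<-\gamma$ on $\mathcal K\setminus\CN$. Choose $H>\CP(E;\Omega)/\gamma$, and let $\eps>0$. The open set
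\[
\mathcal O:=\{HF_E<\eps\}\cap\big(\CN\cup\{F_E<-\gamma\}\big)
\]
contains $\mathcal K$. By the first case above and compactness, $\mu(X_N\notin\mathcal O)$ is exponentially small in $N^d$. By \eqref{eq:laplace} and Proposition~\ref{prop:cost}(iii),
\[
e^{-(\CP(E;\Omega)+o(1))a_N}\le e^{\eps a_N}\mu(X_N\in\CN)+e^{-H\gamma a_N}+e^{2H|U|a_N}\mu(X_N\notin\mathcal O).
\]
The last two terms are negligible compared to the left-hand side. Letting $\eps\to0$ completes the proof.
\end{proof}

\subsection{Droplets and boundary conditions}
\begin{proof}[Proof of Corollary~\ref{cor:droplet}]
The numbers $\CI^+(v)$ and $\CI^0(v)$ are the infima of $I$ over the closed sets $\{\int_Qf\le(1-2v)m_*\}$ and $\{|\int_Qf|\le(1-2v)m_*\}$. By compactness and lower semicontinuity, they are attained and left-continuous in $v$. They are positive, because $I$ vanishes only at $m_*$ and, in the free setting, at $-m_*$.

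Let $E$ be a minimizer. In the free setting we may assume that $|E|\le1/2$. Add to $E$ a small ball $B$ centered at a density point of $Q^\circ\setminus E$. The constraint then holds strictly, and $\CP(E\cup B;\Omega)\le\CP(E;\Omega)+\CP(B;\Omega)$. So both functions are right-continuous, and the infima of $I$ over the corresponding open sets are the same. The two limits now follow from Theorem~\ref{thm:ldp}.

If a translate of $W_v$ fits in $\overline Q$, then by fact (G3) the minimizers for $\CI^+(v)$ are exactly these translates. If we remove an open neighborhood of them from the constraint set, the infimum of $I$ increases strictly. This gives the last statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
The measure with boundary condition $\xi$ has a density with respect to $\mu_N^0$ that is proportional to $\exp(a_N\int_Qb_NX_N)$, where $b_N(x):=\beta N^s\sum_{y\notin\Lambda_N}J(\lfloor Nx\rfloor-y)\xi_y$. On $Q^\circ$, the function $b_N$ converges pointwise to $\beta\int_{Q^c}g(y)|x-y|^{-d-s}\,\rd y$, and $|b_N(x)|\le C\operatorname{dist}(x,Q^c)^{-s}$. Since $s<1$, the convergence holds in $L^1(Q)$. The large deviation principle follows from Theorem~\ref{thm:ldp} and Varadhan's lemma \cite{DZ}. If $g=m_*\chi_{E_0}$, then up to an additive constant, $I^g(m_*\chi_E)$ is $2\beta m_*^2$ times the functional in the definition of $s$-minimality, evaluated at $E\cup E_0$.
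\end{proof}

\subsection{The giant}
\begin{proof}[Proof of Theorem~\ref{thm:giant}]
We couple edges and spins as described before the theorem. A \emph{piece} is the intersection of a finite cluster with $\Lambda_N$, and the \emph{mass} of a set of sites is its size divided by $N^d$. Let $\mathsf m_\infty$ be the mass of $\CC_\infty\cap\Lambda_N$, which is $0$ in the free setting. Let $T(k)$ be the sum of $\mathsf m_\infty$ and the masses of the pieces with at least $k$ sites. For $\delta>0$, call a piece \emph{big} if its mass is at least $\delta$, and put $T:=T(\delta N^d)$. Let $\widetilde M$ be the contribution of $\CC_\infty$ and the big pieces to $M_N$.

\smallskip\noindent
\emph{The big pieces carry the magnetization.} Fix $\eps>0$ and $A<\infty$. We claim that for small $\delta$ and large $N$, with probability at least $1-e^{-Aa_N}$,
\begin{equation}\label{eq:big}
|T-\theta|\le\eps,\qquad|M_N-\widetilde M|\le3\eps.
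\end{equation}
Given the edges, with probability at least $2^{-N^d/k-1}$ all pieces with at least $k$ sites have spin $+1$ and the other pieces have a non-negative total spin. In that case $M_N\ge T(k)$. So by \eqref{eq:volume}, for a large constant $k$ the event $\{T(k)>\theta+\eps\}$ has probability exponentially small in $N^d$. By Hoeffding's inequality, the same holds for the event that the pieces with fewer than $k$ sites contribute more than $\eps$ to $M_N$ in absolute value.

Given the edges, the pieces that are not big contribute to $\int_{Q_i}X_N$ a centered variable of variance at most $\delta j^{-d}$. If $(\delta j^d)^{1/2}\le\eps/4$, then Markov's inequality shows that $Y_j(X_N)\le T+\eps/2$ with conditional probability at least $1/2$. By Proposition~\ref{prop:mixed} with $j$ large, the event $\{T<\theta-\eps\}$ has probability at most $e^{-2Aa_N}$.

Outside these three events, the pieces of intermediate size have total mass $T(k)-T\le2\eps$. This proves \eqref{eq:big}.

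\smallskip\noindent
\emph{The infinite cluster.} We always have $\widetilde M\ge2\mathsf m_\infty-T$. Equality holds when all big pieces have spin $-1$, which has conditional probability at least $2^{-1/\delta}$. So \eqref{eq:big} gives
\begin{align*}
\phi^1(\mathsf m_\infty\le\rho)&\ge\mu^+(M_N\le2\rho-\theta-4\eps)-e^{-Aa_N},\\
\phi^1(\mathsf m_\infty\le\rho)&\le2^{1/\delta}\big(\mu^+(M_N\le2\rho-\theta+4\eps)+e^{-Aa_N}\big).
\end{align*}
Note that $2\rho-\theta=(1-2v)m_*$ for $v=1-\rho/\theta$. The first claim follows from Corollary~\ref{cor:droplet}, by taking $A$ large and $\eps$ small.

\smallskip\noindent
\emph{The largest cluster.} Let $\mathsf m_1$ be the mass of $\CC_N^{(1)}$. On the event \eqref{eq:big} this cluster is big, and $|\widetilde M|\ge2\mathsf m_1-T$. Moreover, some choice of signs of the big pieces gives $|\widetilde M|\le\max(2\mathsf m_1-T,T/3)$. Indeed, if $\mathsf m_1\ge T/3$, give $\CC_N^{(1)}$ one sign and all other big pieces the opposite sign. Otherwise, give each big piece in turn the sign opposite to that of the current sum. For $\rho\ge2\theta/3$ we have $\theta/3\le2\rho-\theta$. So the last two displayed bounds hold with $\phi^0_N$, $\mathsf m_1$, $\mu_N^0$ and $|M_N|$ in place of $\phi^1$, $\mathsf m_\infty$, $\mu^+$ and $M_N$. Corollary~\ref{cor:droplet} gives the limit.

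For $\rho<2\theta/3$, the upper bound follows by monotonicity in $\rho$. For the lower bound, divide $\Lambda_N$ into a bounded number of boxes with at most $\rho N^d$ sites each, and close all edges between different boxes. Each edge is closed with conditional probability at least $e^{-2\beta J_e}$, and these edges have total weight $O(a_N)$.
\end{proof}

\appendix
\section{Facts from geometric measure theory}\label{app:gmt}
We use three standard facts, which hold for every norm $\tau$.
\begin{enumerate}
\item[(G1)] \emph{Approximation.} Let $E\subset\Omega$ satisfy $|E|<\infty$ and $\CP(E;\Omega)<\infty$. Then there are polyhedral sets $E_i\subset\Omega$ with $|E_i\sd E|\to0$ and $\limsup_i\CP(E_i;\Omega)\le\CP(E;\Omega)$.
\item[(G2)] \emph{Covering.} In (S), let $\Per(E;U)<\infty$ and $\eps>0$. Then there are finitely many disjoint closed cubes $\Gamma^i\subset U^\circ$, with centers $x_i$, sides $r_i$ and a face orthogonal to a unit vector $n_i$, such that
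\[
\big|\Gamma^i\cap\big(E\sd\{x:(x-x_i)\cdot n_i<0\}\big)\big|\le\eps r_i^d,\qquad\sum_i\tau(n_i)r_i^{d-1}\ge\CP(E;U)-\eps.
\]
\item[(G3)] \emph{Isoperimetry.} If $|E|=v\in(0,\infty)$, then $\CP(E;\R^d)\ge\CP(W_v;\R^d)=v^{1-\kappa/d}\CP(W_1;\R^d)$. Equality holds only if $E$ is a translate of $W_v$, up to a null set.
\end{enumerate}
For (G1), one approximates $\one_E$ by piecewise affine functions of bounded support and selects a level set by the coarea formula. In (L) the approximation is in $W^{s,1}(\Omega)$ \cite{DPV}. In (M) and (S) it is strict in $BV(\Omega)$, and Reshetnyak's continuity theorem applies \cite{AFP}. Fact (G2) follows from De Giorgi's blow-up theorem \cite{AFP} and Vitali's covering theorem; it is used in the same way in \cite{B99}. For (G3), see \cite{FS} in (L), and \cite{FM} in (M) and (S).

\section{Lattice perimeters: postponed proof}
\begin{lemma}[Lower limits of lattice perimeters]\label{lem:liminf}
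Let $U'$ be an open cube, and suppose that $[A_N]_N\to E$ in $L^1(U')$ along a sequence $N\to\infty$. In (L) and (M), for every $R$,
\[
2\beta m_*^2\liminf a_N^{-1}J^{>R}(\partial_{U'_N}A_N)\ge\CP(E;U').
\]
In (S), we have $\liminf a_N^{-1}J(\partial_{U'_N}A_N)\ge c\Per(E;U')$.
\end{lemma}
\begin{proof}
In (L), keep only the edges longer than $tN$. Their total weight, divided by $a_N$, converges to $\int_{E\cap U'}\int_{U'\setminus E}|x-y|^{-d-s}\one_{\{|x-y|>t\}}\,\rd y\,\rd x$. Let $t\to0$.

In (M) and (S), let $k_z$ be the number of edges of the form $\{x,x+z\}$ in $\partial_{U'_N}A_N$, so that $J(\partial_{U'_N}A_N)=\frac12\sum_zJ(z)k_z$. Take an open cube $U''$ with closure in $U'$, and a small $t>0$. For a unit vector $y$, put
\[
\psi_t(y):=t^{-1}\|\one_E(\cdot+ty)-\one_E\|_{L^1(U'')},
\]
which is continuous in $y$. For $0<|z|\le N/\log N$, let $r:=\lfloor tN/|z|\rfloor$. Splitting a shift by $rz$ into $r$ shifts by $z$ gives
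\[
rk_z\ge N^d\big\|\one_{[A_N]_N}(\cdot+rz/N)-\one_{[A_N]_N}\big\|_{L^1(U'')}=N^d\big(t\psi_t(z/|z|)-o(1)\big),
\]
uniformly in $z$. So $k_z\ge N^{d-1}|z|\big(\psi_t(z/|z|)-o(1)\big)$. Moreover, $\liminf_{t\to0}\psi_t(y)$ is at least the total variation $|D_y\one_E|(U'')\in[0,\infty]$ of the derivative of $\one_E$ in direction $y$.

In (M), we sum over $R<|z|\le N/\log N$. Letting $N\to\infty$ and then $t\to0$, Fatou's lemma gives the lower bound
\[
\frac12\int_{\mathbb S^{d-1}}|D_y\one_E|(U'')\,\rd y=\omega_{d-1}\Per(E;U'').
\]
Here the integral is finite only if $|D_y\one_E|(U'')$ is finite for a basis of directions, that is, only if $E$ has finite perimeter in $U''$. In (S), we sum over $d$ linearly independent vectors in the support of $J$, and obtain the lower bound $c\Per(E;U'')$. Finally, let $U''\uparrow U'$.
\end{proof}

\end{document}
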